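# Disjointness of generalized regular representations for all parameters and all ten classical series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify Olshanski's representations $T_{z,w}$ of $U(\infty)\times U(\infty)$ for all $(z,w)\in\mathbb C^2$. Two of them are disjoint unless their parameters differ by the symmetries $z\mapsto\bar z$, $w\mapsto\bar w$. We prove the same dichotomy for each of the ten classical series of compact symmetric spaces. We also compute the exact polynomial rate at which two nondegenerate $zw$-measures separate, and prove a law of large numbers and a central limit theorem for the diagonal of the random signature.

## 1. Introduction

### 1.1. Known results

For every $(z,w)\in\mathbb C^2$, Olshanski [O1] constructed a unitary representation $T_{z,w}$ of $U(\infty)\times U(\infty)$ as an inductive limit of the biregular representations in $L^2(U(N))$. Two representations are *disjoint* if they have no equivalent nonzero subrepresentations. Equivalently, there is no nonzero bounded intertwining operator between them.

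To my knowledge, the best general disjointness theorem is due to Gorin [G]. It states that $T_{z,w}$ and $T_{\tilde z,\tilde w}$ are disjoint if all of the following hold:

1. none of the four parameters is an integer;
2. $\Re(z+w)>-\frac12$ and $\Re(\tilde z+\tilde w)>-\frac12$;
3. both $\tilde z\notin\{z,\bar z\}$ and $\tilde w\notin\{w,\bar w\}$.

Gorin left three problems open:

- the case where only one parameter changes, which he reduced to a conjecture on thick hooks;
- the range $\Re(z+w)\le-\frac12$, where the distinguished invariant vector and its spectral measure are not available;
- the other nine classical series, where analogous representations come from the constructions of Pickrell [P] and Neretin [N1].

He also proved that the diagonal of the associated random Young diagram is almost surely $O(\log N)$.

The disjointness theorem for the infinite symmetric group is due to Kerov, Olshanski and Vershik [KOV]. Osinenko [Os1, Os2] described the decomposition at integer parameters for $U(\infty)$ and $Sp(\infty)$, and I claim no novelty for comparisons between two representations covered by those descriptions. Spectral measures are described as determinantal processes in [BO1, C].

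### 1.2. New results

The main theorem solves all three problems.

**Theorem 1.**

(a) *Let $z,w,\tilde z,\tilde w$ be arbitrary complex numbers. If $\tilde z\in\{z,\bar z\}$ and $\tilde w\in\{w,\bar w\}$, then $T_{z,w}$ and $T_{\tilde z,\tilde w}$ are equivalent. In all other cases they are disjoint, even after restriction to $U(\infty)\times\{e\}$.*

(b) *Fix any of the ten classical series, and let $T_u$ be its generalized regular representations, where $u$ ranges over $\mathbb C^2$ or $\mathbb C$ (see §3). If each coordinate of $\tilde u$ equals the corresponding coordinate of $u$ or its conjugate, then $T_u$ and $T_{\tilde u}$ are equivalent. Otherwise they are disjoint.*

The equivalence in (a) is a known symmetry [O1, G]. The new assertion is disjointness.

The next two theorems concern measures. Call a quadruple $(z,z',w,w')$ *nondegenerate* if the polynomials
$$q_+(x)=(x-z)(x-z'),\qquad q_-(x)=(x-w)(x-w')$$
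are strictly positive on $\mathbb Z$ and $z+z'+w+w'>-1$. This covers the principal and complementary series of [O1]. Gorin's setting is $z'=\bar z$, $w'=\bar w$.

By [O1], the formulas
$$M_N(\nu)=\frac{\operatorname{Dim}_N^2(\nu)}{C_N}\prod_{i=1}^N\frac1{\Gamma(z-\nu_i+i)\Gamma(z'-\nu_i+i)\Gamma(w+N+1+\nu_i-i)\Gamma(w'+N+1+\nu_i-i)},\tag{1.1}$$
$$C_N=\prod_{i=1}^N\frac{\Gamma(z+z'+w+w'+i)}{\Gamma(z+w+i)\Gamma(z+w'+i)\Gamma(z'+w+i)\Gamma(z'+w'+i)\Gamma(i)}$$
define probability measures, the *$zw$-measures*, on signatures $\nu=(\nu_1\ge\dots\ge\nu_N)\in\mathbb Z^N$. Here $\operatorname{Dim}_N(\nu)$ is the dimension of the corresponding representation of $U(N)$.

These measures are the marginals of a random path $(\nu(N))_{N\ge1}$ in the Gelfand–Tsetlin graph. They also have a unique representation $M_N=\int M_N^\omega\,\sigma(d\omega)$, where the probability measures $M_N^\omega$ come from the extreme characters of $U(\infty)$. The measure $\sigma$ is the *spectral measure*.

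For a monic quadratic $q$ with roots $z,z'$, put $S(q)=\sin\pi z\,\sin\pi z'$. If $q$ and $\tilde q$ are positive on $\mathbb Z$, let $\gamma(q,\tilde q)$ be the unique real number $\gamma$ such that $\frac12(q+\tilde q)-\gamma$ is positive on $\mathbb Z$ and
$$S\bigl(\tfrac12(q+\tilde q)-\gamma\bigr)=\sqrt{S(q)S(\tilde q)}.$$
Existence and uniqueness are shown in §4.

**Theorem 2.** *For any two nondegenerate quadruples,*
$$\log\sum_\nu\sqrt{M_N(\nu)\tilde M_N(\nu)}=-\bigl(\gamma(q_+,\tilde q_+)+\gamma(q_-,\tilde q_-)\bigr)\log N+O(\log\log N).$$
*If $(q_+,q_-)\ne(\tilde q_+,\tilde q_-)$, then the sum of the two $\gamma$'s is positive and the spectral measures are mutually singular.*

Let $\nu^+$ and $\nu^-$ be the Young diagrams formed by the positive coordinates of $\nu$ and by the absolute values of its negative coordinates. Let $d^\pm(\nu)$ be the lengths of their main diagonals. Put $\Sigma_j(q)=\sum_{c\in\mathbb Z}q(c)^{-j}$.

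**Theorem 3.** *For a nondegenerate quadruple, almost surely*
$$\lim_{N\to\infty}\frac{d^+(\nu(N))}{\log N}=\frac1{\Sigma_1(q_+)}=\frac{(z-z')\sin\pi z\,\sin\pi z'}{\pi\sin\pi(z-z')}.$$
*The last expression means $\pi^{-2}\sin^2\pi z$ when $z=z'$. The same holds for $d^-$ with $w,w'$. The two variables*
$$\frac{d^\pm(\nu(N))-\Sigma_1(q_\pm)^{-1}\log N}{\sqrt{\log N}}$$
*converge jointly in law to independent centered Gaussians with variances $\Sigma_2(q_\pm)/\Sigma_1(q_\pm)^3$.*

In particular, every row $\nu_i(N)$ tends to $+\infty$ almost surely. This is Gorin's thick hook conjecture [G, §5]. The limit in Theorem 3 equals the density of the tail process of [BO2], whose relevance Gorin anticipated. Propositions 9–11 give versions of these asymptotics for all ten series.

### 1.3. Method

As in [KOV, G], we reduce disjointness to a statement about probability measures on highest weights, and we use product formulas in the contents of boxes. As in Kakutani's theorem [Kak], we measure separation by the Hellinger affinity.

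The new step is a comparison with a third member of the same family. Up to normalization, the probability of a diagram is a product of values of a monic quadratic $q$. The normalizing factor is a power of $N$ whose exponent is affine in $q$. We compare the geometric mean $\sqrt{q\tilde q}$ with the quadratic $\frac12(q+\tilde q)-s$. The inequality of arithmetic and geometric means leaves room to take $s>0$, and this gains a power of $N$.

## 2. The ten series

This section recalls known facts. A reader interested only in $U(\infty)$ may take $X_N=U(N)$, $\theta=\ell=1$ and $h_N=N$ throughout.

### 2.1. Matrix models

Fix one of the following series $X_N=G_N/K_N$, where $k\ge0$ is a fixed integer.

| Type | $X_N$ | $\theta$ | $(a,b)$ |
|---|---|---|---|
| A | $U(N)/O(N)$ | $1/2$ | |
| A | $U(N)$ | $1$ | |
| A | $U(2N)/Sp(N)$ | $2$ | |
| BC | $O(2N+k)/(O(N+k)\times O(N))$ | $1/2$ | $(\frac{k-1}2,-\frac12)$ |
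| BC | $U(2N+k)/(U(N+k)\times U(N))$ | $1$ | $(k,0)$ |
| BC | $Sp(2N+k)/(Sp(N+k)\times Sp(N))$ | $2$ | $(2k+1,1)$ |
| BC | $Sp(N)/U(N)$ | $1/2$ | $(0,0)$ |
| BC | $SO(4N)/U(2N)$ | $2$ | $(0,0)$ |
| BC | $SO(2N+1)$ | $1$ | $(\frac12,-\frac12)$ |
| BC | $Sp(N)$ | $1$ | $(\frac12,\frac12)$ |

Classical groups are taken in their defining complex representations.

If $X_N$ is a group, then $G_N=X_N\times X_N$ acts by two-sided translations, and $\mathfrak p_N$ denotes the Lie algebra of $X_N$. Otherwise, let $\tau$ be the involution of $G_N$ with fixed group $K_N$, and let $\mathfrak p_N$ be its $(-1)$-eigenspace in the Lie algebra. We then identify $X_N$ with the orbit of the identity matrix under $U\mapsto gU\tau(g)^{-1}$. In both cases $X_N=\exp\mathfrak p_N$ is a set of unitary matrices. It carries an invariant probability measure, which we call uniform.

Order the coordinates so that the matrices defining $G_N$ and $\tau$ are block diagonal, with one new block at each step $N\to N+1$. Embed $G_n$ in $G_N$ by $g\mapsto\operatorname{diag}(g,1)$, and put $G=\bigcup G_N$.

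The space $\mathfrak p_N$ is cut out by equations $Y^\sharp=\pm Y$. Here each $\sharp$ is a real-linear automorphism or anti-automorphism of the matrix algebra that respects the blocks. Hence:

$(*)$ $\mathfrak p_N$ is closed under real odd polynomials, and taking the upper left corner maps $\mathfrak p_N$ to $\mathfrak p_n$.

In type A, the eigenvalues of $U\in X_N$ are $e^{it_1},\dots,e^{it_N}$. Their density is proportional to $\prod_{j<l}|e^{it_j}-e^{it_l}|^{2\theta}$.

In type BC, the eigenvalues are $e^{\pm it_1},\dots,e^{\pm it_N}$, together with a fixed number of 1's. The variables $x_j=\cos^2(t_j/2)$ have density proportional to $\prod_{j<l}|x_j-x_l|^{2\theta}\prod_jx_j^b(1-x_j)^a$.

In both types the variable eigenvalues have a common multiplicity, 1 or 2, which depends only on the series.

We have $L^2(X_N)=\bigoplus_{\nu\in\Lambda_N}H_\nu$, where the $H_\nu$ are pairwise inequivalent irreducible representations of $G_N$. In type A, $\Lambda_N$ is the set of signatures of length $N$, and the spherical functions are Jack polynomials. In type BC, $\Lambda_N$ is the set of partitions with at most $N$ parts, and the spherical functions are multivariate Jacobi polynomials. See [O2, OO].

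Let $\varphi_\nu\in H_\nu$ be the spherical function with $\varphi_\nu(1)=1$. Put $e_\nu=(\dim H_\nu)\varphi_\nu$, and let $\Pi_\nu$ be the projection onto $H_\nu$. We regard the sets $\Lambda_N$ as disjoint, so $\nu$ determines $N$.

### 2.2. The basic expansion

In type A, put $\mathcal E=\{+,-\}$ and $u=(u_+,u_-)=(z,w)$. Using the principal logarithm, define
$$\zeta_N=\sum_j\log(1+e^{it_j}),\qquad f_u^N=\exp(z\zeta_N+w\overline{\zeta_N}),\qquad h_N=1+\theta(N-1).$$
In type BC, put $\mathcal E=\{+\}$, $u=u_+=z$ and $\nu^+=\nu^-=\nu$. Define
$$\zeta_N=\sum_j\log x_j,\qquad f_u^N=\exp(z\zeta_N),\qquad h_N=a+b+2+2\theta(N-1).$$

Let $\mathbb L=\mathbb Z+\theta\mathbb Z=\ell^{-1}\mathbb Z$, so that $\ell=2$ if $\theta=\frac12$ and $\ell=1$ otherwise. In every case
$$h_N\in\mathbb L,\qquad h_N\ge1+\theta(N-1).\tag{2.1}$$

Number the rows and columns of Young diagrams from $0$. The *content* of the box $(i,j)$ is $j-\theta i\in\mathbb L$. Let $n_c(\mu)$ be the number of boxes of $\mu$ with content $c$. For $\nu\in\Lambda_N$, $\epsilon\in\mathcal E$ and $c\in\mathbb L$, put
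$$m_c^\epsilon(\nu)=n_c(\nu^\epsilon)-n_{-h_N-c}(\nu^{-\epsilon}),\qquad \Phi_\nu(u)=\prod_{\epsilon\in\mathcal E}\prod_{c\in\mathbb L}(u_\epsilon-c)^{m_c^\epsilon(\nu)}.$$
Thus, in types A and BC respectively,
$$\Phi_\nu=\prod_{\square\in\nu^+}\frac{z-c(\square)}{w+h_N+c(\square)}\prod_{\square\in\nu^-}\frac{w-c(\square)}{z+h_N+c(\square)},\qquad \Phi_\nu=\prod_{\square\in\nu}\frac{z-c(\square)}{z+h_N+c(\square)}.$$

Write $(y)_z=\Gamma(y+z)/\Gamma(y)$. We use the following known evaluation.

**Expansion formula.** *If $\Re u_\epsilon>0$ for all $\epsilon$, then in $L^2(X_N)$*
$$f_u^N=I_N(u)\sum_{\nu\in\Lambda_N}\Phi_\nu(u)\,e_\nu.\tag{2.2}$$
*The integral $I_N(u)=\int f_u^N$ equals, in types A and BC respectively,*
$$\prod_{j=0}^{N-1}\frac{(1+\theta j)_{z+w}}{(1+\theta j)_z(1+\theta j)_w},\qquad\prod_{j=0}^{N-1}\frac{(b+1+\theta j)_z}{(a+b+2+\theta(N+j-1))_z}.\tag{2.3}$$

The formulas (2.3) are the Morris and Selberg integrals [FW]. In type A, (2.2) is the circular form of Kadell's integral [Kad]; see [O2, N2], and [O1] for $U(N)$. For type BC see [OOs]. That case also follows from the Bernstein–Sato identity [Z, Theorem 2.1], which determines $\Phi_\nu(z-1)/\Phi_\nu(z)$, because the normalized coefficient tends to $1$ as $z\to+\infty$. We have written the ratios of Gamma functions in these sources as products over boxes.

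## 3. The representations and their transition probabilities

### 3.1. Construction

The construction is that of [P, N1, O1]. We give the details because we need it for all parameters.

**Lemma 4.** *For $N>n\ge1$ there are almost everywhere defined $G_n$-equivariant maps $p=p_{n,N}:X_N\to X_n$, compatible under composition, with the following property. If $U$ is uniform on $X_N$, then $p(U)$ is uniform on $X_n$ and independent of*
$$\eta(U)=\zeta_N(U)-\zeta_n(p(U)).$$

*Proof.* The set $X_N^\circ=\{U\in X_N:\det(1+U)\ne0\}$ has full measure. The Cayley transform $U\mapsto2(1+U)^{-1}-1$ sends $e^Y$ to $-\tanh(Y/2)$, and its inverse is $Y\mapsto\exp(-2\operatorname{artanh}Y)$. For a given anti-Hermitian $Y$, both $\tanh(Y/2)$ (when defined) and $\operatorname{artanh}Y$ are real odd polynomials in $Y$. By $(*)$, the Cayley transform is therefore a homeomorphism $X_N^\circ\to\mathfrak p_N$. In particular $X_N^\circ$ is connected.

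Write $U\in X_N^\circ$ in blocks $U_{ij}$, where $U_{11}$ has the size of the matrices in $X_n$. If $U_{22}v=-v$, then unitarity gives $U(0,v)=-(0,v)$, so $v=0$. We can thus define
$$p(U)=U_{11}-U_{12}(1+U_{22})^{-1}U_{21}.$$
By the Schur complement formula, $(1+p(U))^{-1}$ is the upper left corner of $(1+U)^{-1}$. So in Cayley coordinates $p$ takes the corner. By $(*)$ it maps $X_N^\circ$ to $X_n^\circ$, and these maps are compatible under composition.

The Schur formula also gives $\det(1+U)=\det(1+p(U))\det(1+U_{22})$. Hence
$$\operatorname{tr}\log(1+U)=\operatorname{tr}\log(1+p(U))+\operatorname{tr}\log(1+U_{22})$$
modulo $2\pi i$. All three matrices have spectrum in the open right half-plane, so all three terms are continuous on $X_N^\circ$. The identity holds exactly at $U=1$, and therefore everywhere.

Up to an additive constant, $\zeta_N$ is a multiple of $\operatorname{tr}\log(1+U)$, with a coefficient independent of $N$. So $\eta$ is a function of $U_{22}$.

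Finally, $G_n$ preserves $U_{22}$, commutes with $p$, and is transitive on $X_n$. For every bounded function $\psi\ge0$, the image of the measure $\psi(U_{22})\,dU$ under $p$ is therefore a multiple of the uniform measure. This proves the lemma. ∎

Fix $R>0$ and let $\mathcal U_R=\{u:\Re u_\epsilon>-R\text{ for all }\epsilon\}$. Put $J_{n,N}=I_N/I_n$. By (2.3), the ratio $J_{j,j+1}$ equals, in the two types,
$$\frac{(1+\theta j)_{z+w}}{(1+\theta j)_z(1+\theta j)_w},\qquad\frac{(b+1+\theta j)_z\,(a+b+2+\theta(j-1))_z}{(a+b+2+\theta(2j-1))_z\,(a+b+2+2\theta j)_z}.\tag{3.1}$$
Hence there is $n_0(R)$ such that $J_{n,N}$ is holomorphic and has no zeros on $\mathcal U_{2R}$ whenever $N>n\ge n_0(R)$. Assume this from now on.

Let $g_u=f_u^N/(f_u^n\circ p)$. This is $e^{z\eta+w\bar\eta}$ in type A and $e^{z\eta}$ in type BC. By Lemma 4,
$$\int g_u=J_{n,N}(u)\tag{3.2}$$
when all $\Re u_\epsilon>0$.

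Formula (3.2) extends to $\mathcal U_{2R}$. Indeed, the Laplace transform $\int e^{t\Re\eta}$ equals $J_{n,N}(t/2,t/2)$ or $J_{n,N}(t)$ for $t>0$. By Landau's theorem [W, Ch. II, §5], a finite endpoint of the interval of convergence of the Laplace transform of a positive measure is a singular point. So the transform is finite for $t>-4R$ in type A and for $t>-2R$ in type BC. Since $\Im\eta$ is bounded, the integral in (3.2) converges absolutely and locally uniformly on $\mathcal U_{2R}$. The identity follows by analytic continuation. It also follows that $u\mapsto g_u\in L^2(X_N)$ is holomorphic on $\mathcal U_R$.

For $u\in\mathcal U_R$, define the $G_n$-equivariant operator
$$L_u=L_u^{n,N}:L^2(X_n)\to L^2(X_N),\qquad L_uF=J_{n,N}(u)^{-1}\,g_u\cdot(F\circ p).$$
Put $(z,w)^\dagger=(w,z)$ in type A and $z^\dagger=z$ in type BC. Then $g_u\,\overline{g_{\overline{u'}}}=g_{u+u'^\dagger}$. Lemma 4 and (3.2) give
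$$\langle L_uF,L_{\overline{u'}}F'\rangle=\frac{\langle F,F'\rangle}{Z_{n,N}(u,u')},\qquad Z_{n,N}(u,u')=\frac{J_{n,N}(u)J_{n,N}(u')}{J_{n,N}(u+u'^\dagger)}.\tag{3.3}$$
Thus the operators $V_u^{n,N}=Z_{n,N}(u,\bar u)^{1/2}L_u^{n,N}$ are isometries, compatible under composition.

**Definition.** $T_u$ is the representation of $G$ in the Hilbert inductive limit $\mathcal H_u$ of the spaces $L^2(X_n)$, for large $n$, under the isometries $V_u^{n,N}$.

Since $R$ is arbitrary, this defines $T_u$ for all complex $u$. For $X_N=U(N)$, the one-step embedding is
$$F\mapsto\mathrm{const}\cdot(1+U_{NN})^z(1+\overline{U_{NN}})^w\,F(p(U)),$$
so $T_u$ is Olshanski's $T_{z,w}$. The phases of the constants do not affect the inductive limit.

### 3.2. Transition probabilities

For $\lambda\in\Lambda_n$ and $\nu\in\Lambda_N$, write $m_c^\epsilon(\nu/\lambda)=m_c^\epsilon(\nu)-m_c^\epsilon(\lambda)$. We use the convention $0^0=1$.

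**Lemma 5.** *There are $G_n$-equivariant maps $E_{\lambda\nu}:H_\lambda\to H_\nu$, independent of $u$, such that for $u\in\mathcal U_R$*
$$\Pi_\nu L_u|_{H_\lambda}=\prod_{\epsilon,c}(u_\epsilon-c)^{m_c^\epsilon(\nu/\lambda)}\,E_{\lambda\nu}.\tag{3.4}$$
*The right side means zero if $E_{\lambda\nu}=0$. If $E_{\lambda\nu}\ne0$, then $m_c^\epsilon(\nu/\lambda)\ge0$ for all $c>-R$.*

*Proof.* First let $\Re u_\epsilon>0$ and $u_\epsilon\notin\mathbb L$ for all $\epsilon$. By definition, $L_u(f_u^n/I_n(u))=f_u^N/I_N(u)$. Let $Q_\lambda$ be the projection onto the $G_n$-isotypic component of type $H_\lambda$. It commutes with $L_u$ and with $\Pi_\nu$. Applying $\Pi_\nu Q_\lambda$ and using (2.2), we get
$$\Phi_\lambda(u)\,\Pi_\nu L_ue_\lambda=\Phi_\nu(u)\,Q_\lambda e_\nu.$$
So the equivariant map $(\Phi_\lambda(u)/\Phi_\nu(u))\,\Pi_\nu L_u|_{H_\lambda}$ sends the cyclic vector $e_\lambda$ to a vector independent of $u$. The map itself is therefore independent of $u$. Call it $E_{\lambda\nu}$.

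The left side of (3.4) is holomorphic on $\mathcal U_R$. Hence the identity extends to $\mathcal U_R$, and its right side has no poles there. ∎

By Schur's lemma, $E_{\lambda\nu}^*E_{\lambda\nu}$ is a scalar $D_{\lambda\nu}\ge0$. Given $u,u'\in\mathcal U_R$, put
$$q_\epsilon(x)=(x-u_\epsilon)(x-u'_\epsilon),\qquad\mathbf q=(q_\epsilon)_{\epsilon\in\mathcal E}.$$
By (3.3) and (3.4), the numbers
$$P_N^{\mathbf q}(\nu)=Z_{n,N}(u,u')\,D_{\lambda\nu}\prod_{\epsilon,c}q_\epsilon(c)^{m_c^\epsilon(\nu/\lambda)},\qquad\nu\in\Lambda_N,\tag{3.5}$$
sum to $1$. In particular $Z_{n,N}(u,u')$ depends only on $\mathbf q$. If $u'=\bar u$, then for every unit vector $\xi\in H_\lambda$,
$$P_N^{\mathbf q}(\nu)=\|\Pi_\nu V_u^{n,N}\xi\|^2.\tag{3.6}$$

We next estimate the normalizing factor. Stirling's formula gives
$$\log(y)_z=z\log y+\frac{z(z-1)}{2y}+O(y^{-2}),$$
locally uniformly in $z$. So by (3.1), $\log J_{j,j+1}(u)$ equals, in the two types,
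$$\frac{zw}{\theta j}+O(j^{-2}),\qquad A_jz+\frac{z^2}{2\theta j}+O(j^{-2}),$$
with $A_j$ independent of $z$. Substituting in (3.3), we obtain in both types
$$\log Z_{j,j+1}(u,u')=-\frac1{\theta j}\sum_\epsilon q_\epsilon(0)+O(j^{-2}),\tag{3.7}$$
locally uniformly in the parameters.

### 3.3. Two systems of measures

Let $\mathcal Q$ be the set of real monic quadratics that are nonnegative on $\mathbb L$. Let $\mathcal Q^+$ consist of those strictly positive on $\mathbb L$. Write $q(x)=(x-\alpha)^2+\beta$ and call $\alpha$ the *center* of $q$. Then
$$q\in\mathcal Q\iff\beta\ge-\operatorname{dist}(\alpha,\mathbb L)^2,\tag{3.8}$$
and strict inequality characterizes $\mathcal Q^+$. In particular, the roots of $q\in\mathcal Q$ have real part at least $\alpha-\frac12$.

We treat two *systems* of probability measures $P_N^{\mathbf q}$ together.

**(I)** Fix a series, $R>0$, $n\ge n_0(R)$ and $\lambda\in\Lambda_n$, and define $P_N^{\mathbf q}$ by (3.5). The allowed parameters are the tuples $\mathbf q\in\mathcal Q^{\mathcal E}$ whose centers all exceed $1-R$.

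**(II)** Take the series $U(N)$ and $P_N^{\mathbf q}=M_N$. The allowed parameters are the nondegenerate quadruples. Formula (1.1) is exactly (3.5) with $n=0$, $m_c^\epsilon(\lambda)=0$ and $D_{\lambda\nu}=\operatorname{Dim}_N^2(\nu)$. Here $Z_{0,N}=M_N(0)>0$ is given by the formula in (3.3), with $I_0=1$.

Write $Z_N(\mathbf q)$ for the normalizing factor in (3.5). Both systems have the following properties.

- **(P1)** If $\mathbf q$ is allowed, $q_\epsilon(c)=0$ and $D_{\lambda\nu}\ne0$, then $m_c^\epsilon(\nu/\lambda)\ge0$. This follows from Lemma 5 in (I) and is vacuous in (II).
- **(P2)** The sequence $N^{\sum_\epsilon q_\epsilon(0)/\theta}Z_N(\mathbf q)$ converges, locally uniformly, to a positive continuous function of $\mathbf q$. This follows by summing (3.7).
- **(P3)** Let $\mathbf q,\tilde{\mathbf q}$ be allowed and $s\in\mathbb R^{\mathcal E}$. Then $\frac12(\mathbf q+\tilde{\mathbf q})+s$ is allowed whenever its components lie in $\mathcal Q^+$. Indeed, the remaining restrictions are linear inequalities on the centers.

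Below, constants may depend on the system and on the fixed parameters, but not on $N$ or $\nu$.

## 4. Three elementary lemmas

For $q=(x-z)(x-z')=(x-\alpha)^2+\beta\in\mathcal Q$, put
$$S(q)=\sin(\pi\ell z)\sin(\pi\ell z')=\sin^2(\pi\ell\alpha)+\sinh^2(\pi\ell\sqrt\beta).$$

**Lemma 6.** *For a fixed center, $S$ is a continuous strictly increasing function of $\beta$ that maps the range (3.8) onto $[0,\infty)$. It is positive exactly on $\mathcal Q^+$. For $q\in\mathcal Q$ and $r\in\mathcal Q^+$,*
$$\lim_{M\to\infty}\prod_{c\in\mathbb L,\ |c|\le M}\frac{q(c)}{r(c)}=\frac{S(q)}{S(r)}.\tag{4.1}$$

*Proof.* Put $\delta=\operatorname{dist}(\alpha,\mathbb L)\le1/(2\ell)$. For $-\delta^2\le\beta\le0$ we have $S=\sin^2(\pi\ell\delta)-\sin^2(\pi\ell\sqrt{-\beta})$, which increases strictly from $0$. For $\beta\ge0$, it increases strictly to infinity. Formula (4.1) is Euler's product for the sine, applied to each root. ∎

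For $q,\tilde q\in\mathcal Q$, Lemma 6 gives a unique real number $\gamma=\gamma(q,\tilde q)$ such that
$$\tfrac12(q+\tilde q)-\gamma\in\mathcal Q,\qquad S\bigl(\tfrac12(q+\tilde q)-\gamma\bigr)=\sqrt{S(q)S(\tilde q)}.\tag{4.2}$$
This extends the definition in §1.2.

**Lemma 7.** *We have $\gamma(q,q)=0$. If $q\ne\tilde q$ have no common zero in $\mathbb L$, then $\gamma(q,\tilde q)>0$.*

*Proof.* The first assertion is clear. For the second, $r=\frac12(q+\tilde q)$ lies in $\mathcal Q^+$. On $\mathbb L$ we have $\sqrt{q\tilde q}\le r$, with equality at no more than one point. By (4.1), $\sqrt{S(q)S(\tilde q)}<S(r)$. Monotonicity of $S$ gives $\gamma>0$. ∎

For $\nu\in\Lambda_N$, put
$$d^\epsilon(\nu)=n_0(\nu^\epsilon),\qquad d(\nu)=\sum_{\epsilon\in\mathcal E}d^\epsilon(\nu).$$
For $\theta=1$, these $d^\epsilon$ are the diagonal lengths. For $g:\mathbb L\to\mathbb R$, put $\|g\|=\sup_c(1+c^2)|g(c)|$.

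**Lemma 8.** *Fix $\lambda$. There is a constant $C$ such that for all $N$, $\nu\in\Lambda_N$, $\epsilon\in\mathcal E$ and $g$ with $\|g\|<\infty$,*
$$\Bigl|\sum_cg(c)\,m_c^\epsilon(\nu/\lambda)-d^\epsilon(\nu)\sum_cg(c)\Bigr|\le C\|g\|\log(2+d(\nu)).$$

*Proof.* Put $v=(\ell,\ell\theta)$. The boxes of the quadrant with content $c$ form a chain $b_c,\ b_c+v,\ b_c+2v,\dots$, and $b_0=(0,0)$. The first box $b_c=(i,j)$ satisfies $i<\ell$ or $j<\ell\theta$. Since $j-\theta i=c$ and $\ell\theta\ge1$, either case gives
$$(0,0)\le b_c\le(|c|+1)v$$
coordinatewise. A Young diagram $\mu$ is closed downward in this order. Hence
$$n_0(\mu)-|c|-2\le n_c(\mu)\le n_0(\mu).$$

Now suppose that $\mu$ has at most $N$ rows and that $(i,j)\in\mu$ has content $-h_N-c$. By (2.1),
$$-c=h_N+j-\theta i\ge1+\theta(N-1-i).$$
Since $\theta\ge\frac12$, at most $2|c|$ rows satisfy this inequality. Each row has at most one box of a given content. So $n_{-h_N-c}(\mu)\le\min(n_0(\mu),2|c|)$.

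Combining these bounds gives
$$|m_c^\epsilon(\nu)-d^\epsilon(\nu)|\le\min\bigl(2d(\nu),\,3|c|+2\bigr).$$
Multiply by $\|g\|/(1+c^2)$ and sum over $c$. The terms with $|c|\le d(\nu)$ contribute $O(\|g\|\log(2+d(\nu)))$, and the others contribute $O(\|g\|)$. The fixed, finitely supported sequence $m_c^\epsilon(\lambda)$ contributes a further $O(\|g\|)$. ∎

## 5. Disjointness

Fix a system and allowed parameters $\mathbf q,\tilde{\mathbf q}$. Put
$$\mathcal A_N=\sum_{\nu\in\Lambda_N}\sqrt{P_N^{\mathbf q}(\nu)P_N^{\tilde{\mathbf q}}(\nu)},\qquad\gamma_*=\frac1\theta\sum_\epsilon\gamma(q_\epsilon,\tilde q_\epsilon).$$

**Proposition 9.** *For every $\gamma'<\gamma_*$, we have $\mathcal A_N=O(N^{-\gamma'})$.*

*Proof.* Choose real numbers $s_\epsilon<\gamma(q_\epsilon,\tilde q_\epsilon)$, possibly negative, with $\sum_\epsilon s_\epsilon=\theta\gamma'$. Put
$$r_\epsilon=\tfrac12(q_\epsilon+\tilde q_\epsilon)-s_\epsilon.$$
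By Lemma 6 and (4.2), $r_\epsilon\in\mathcal Q^+$ and $S(r_\epsilon)>\sqrt{S(q_\epsilon)S(\tilde q_\epsilon)}$. By (P3), $\mathbf r=(r_\epsilon)$ is allowed. Define
$$g_\epsilon(c)=\log\frac{\sqrt{q_\epsilon(c)\tilde q_\epsilon(c)}}{r_\epsilon(c)}\in[-\infty,\infty).$$
The polynomial $q_\epsilon\tilde q_\epsilon-r_\epsilon^2$ has degree at most $2$, so $g_\epsilon(c)=O(c^{-2})$ as $|c|\to\infty$. By (4.1),
$$\sum_cg_\epsilon(c)=\log\frac{\sqrt{S(q_\epsilon)S(\tilde q_\epsilon)}}{S(r_\epsilon)}<0.$$

The value $-\infty$ occurs only at the finitely many zeros of $q_\epsilon\tilde q_\epsilon$ in $\mathbb L$. Replace these values by finite numbers negative enough that the sum remains negative. Then $\|g_\epsilon\|<\infty$.

By (P1), the exponents in (3.5) at the modified points are nonnegative whenever $D_{\lambda\nu}\ne0$. So for every $\nu$,
$$\sqrt{P_N^{\mathbf q}(\nu)P_N^{\tilde{\mathbf q}}(\nu)}\le\frac{\sqrt{Z_N(\mathbf q)Z_N(\tilde{\mathbf q})}}{Z_N(\mathbf r)}\,\exp\Bigl(\sum_{\epsilon,c}g_\epsilon(c)\,m_c^\epsilon(\nu/\lambda)\Bigr)P_N^{\mathbf r}(\nu).\tag{5.1}$$

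By (P2), the first factor on the right is of order $N^{-\sum s_\epsilon/\theta}=N^{-\gamma'}$. By Lemma 8, the argument of the exponential is at most
$$-\delta\,d(\nu)+C\log(2+d(\nu))$$
for some $\delta>0$. This is bounded above independently of $N$ and $\nu$. Summing (5.1) over $\nu$ proves the proposition, because $P_N^{\mathbf r}$ is a probability measure. ∎

**Proof of Theorem 1.** Given $u$ and $\tilde u$, put
$$q_\epsilon(x)=(x-u_\epsilon)(x-\overline{u_\epsilon}),\qquad\tilde q_\epsilon(x)=(x-\tilde u_\epsilon)(x-\overline{\tilde u_\epsilon}).$$
These polynomials lie in $\mathcal Q$. The condition for equivalence in the theorem is $\mathbf q=\tilde{\mathbf q}$. Choose $R$ so that all centers exceed $1-R$.

*Suppose $\mathbf q\ne\tilde{\mathbf q}$.* If $q_\epsilon$ and $\tilde q_\epsilon$ have a common real zero $c$, then both equal $(x-c)^2$. So Lemma 7 gives $\gamma_*>0$.

Let $B:\mathcal H_u\to\mathcal H_{\tilde u}$ be a bounded intertwining operator. Fix $n\ge n_0(R)$ and $\lambda,\mu\in\Lambda_n$. Take unit vectors $\xi\in H_\lambda\subset\mathcal H_u$ and $\tilde\xi\in H_\mu\subset\mathcal H_{\tilde u}$.

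If $\lambda\ne\mu$, then $\langle B\xi,\tilde\xi\rangle=0$ by Schur's lemma for $G_n$.

If $\lambda=\mu$, decompose both vectors at a level $N>n$:
$$\xi=\sum_{\nu\in\Lambda_N}\xi_\nu,\qquad\tilde\xi=\sum_{\nu\in\Lambda_N}\tilde\xi_\nu.$$
By Schur's lemma for $G_N$, we have $\langle B\xi_\nu,\tilde\xi_{\nu'}\rangle=0$ for $\nu\ne\nu'$. By (3.6) and Proposition 9 for system (I),
$$|\langle B\xi,\tilde\xi\rangle|\le\|B\|\sum_\nu\|\xi_\nu\|\,\|\tilde\xi_\nu\|=\|B\|\,\mathcal A_N\longrightarrow0.$$

Thus all matrix coefficients of $B$ between the two copies of $L^2(X_n)$ vanish, for every large $n$. These subspaces increase and have dense union, so $B=0$.

For $X_N=U(N)$, the space $H_\nu$ is the tensor product of an irreducible representation of $U(N)$ with its dual. The $H_\nu$ therefore remain pairwise disjoint under $U(N)\times\{e\}$. The same argument then applies if $B$ intertwines only $U(\infty)\times\{e\}$.

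*Suppose $\mathbf q=\tilde{\mathbf q}$.* Whenever $\tilde u_\epsilon\ne u_\epsilon$, we have $\tilde u_\epsilon=\overline{u_\epsilon}\notin\mathbb R$. Let $\Omega_N$ be the unitary operator on $L^2(X_N)$ that acts on $H_\nu$ by the scalar
$$\prod_{\epsilon:\ \tilde u_\epsilon\ne u_\epsilon}\ \prod_c\Bigl(\frac{\overline{u_\epsilon}-c}{u_\epsilon-c}\Bigr)^{m_c^\epsilon(\nu)}.$$
It commutes with $G_N$. By (3.4), $\Omega_NL_u^{n,N}=L_{\tilde u}^{n,N}\Omega_n$. Dividing both sides by their common norm gives $\Omega_NV_u^{n,N}=V_{\tilde u}^{n,N}\Omega_n$. So the operators $\Omega_N$ define a unitary equivalence between $T_u$ and $T_{\tilde u}$. ∎

## 6. The diagonal and the exact exponent

For $q\in\mathcal Q^+$, put $\Sigma_j(q)=\sum_{c\in\mathbb L}q(c)^{-j}$. Write $\mathbb E_N^{\mathbf q}$ for expectation under $P_N^{\mathbf q}$.

**Proposition 10.** *Fix a system and an allowed $\mathbf q$ with components in $\mathcal Q^+$. Put $\kappa_\epsilon=1/(\theta\Sigma_1(q_\epsilon))$.*

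(a) *For each $K>0$, $\mathbb E_N^{\mathbf q}(2+d)^K=O((\log N)^K)$.*

(b) *For each $\delta>0$ there is $\delta'>0$ such that*
$$P_N^{\mathbf q}\bigl(|d^\epsilon-\kappa_\epsilon\log N|>\delta\log N\bigr)=O(N^{-\delta'}).$$

(c) *The variables $(d^\epsilon-\kappa_\epsilon\log N)/\sqrt{\log N}$ converge jointly in law to independent centered Gaussians with variances $\Sigma_2(q_\epsilon)/(\theta\Sigma_1(q_\epsilon)^3)$.*

*Proof.* Let $t\in\mathbb R^{\mathcal E}$. By Lemma 6, there is a unique $s_\epsilon=s_\epsilon(t_\epsilon)$ such that $q_\epsilon+s_\epsilon\in\mathcal Q^+$ and
$$\sum_c\log\Bigl(1+\frac{s_\epsilon}{q_\epsilon(c)}\Bigr)=t_\epsilon.$$
The left side is real analytic in $s_\epsilon$ with positive derivative. So $s_\epsilon$ is real analytic in $t_\epsilon$, and near $t=0$
$$\psi(t):=\frac1\theta\sum_\epsilon s_\epsilon(t_\epsilon)=\sum_\epsilon\Bigl(\kappa_\epsilon t_\epsilon+\frac{\Sigma_2(q_\epsilon)}{2\theta\Sigma_1(q_\epsilon)^3}\,t_\epsilon^2\Bigr)+O(|t|^3).\tag{6.1}$$

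By (P3), $\mathbf q+s(t)$ is allowed. Denote its measure and expectation by $P_N^t$ and $\mathbb E_N^t$, and put $\mathbf d=(d^\epsilon)_\epsilon$.

For $t$ in a compact set, $\|\log(1+s_\epsilon/q_\epsilon)\|=O(|t|)$. Formula (3.5), property (P2) and Lemma 8 therefore give
$$P_N^t(\nu)=\rho_N(t)\,N^{-\psi(t)}\,e^{t\cdot\mathbf d(\nu)}\,(2+d(\nu))^{O(|t|)}\,P_N^0(\nu),\tag{6.2}$$
uniformly in $N$, in $\nu$, and in $t$ in that set. Here $\rho_N$ converges locally uniformly to a positive continuous function that equals $1$ at $t=0$.

Compare (6.2) at $t$ and at $t'=t+(2,\dots,2)$. This gives
$$e^{2d}(2+d)^{-C}P_N^t\le CN^CP_N^{t'}.$$
Summing over $\nu$ yields $\mathbb E_N^te^d\le C'N^C$. Hence $P_N^t(d>C\log N+x)\le C'e^{-x}$ for $x\ge0$, and
$$\mathbb E_N^t(2+d)^K=O((\log N)^K)\tag{6.3}$$
uniformly for $t$ in compact sets. This proves (a).

For $0\le y\le K$, Jensen's inequality gives
$$\mathbb E(2+d)^y\le\bigl(\mathbb E(2+d)^K\bigr)^{y/K},\qquad\mathbb E(2+d)^{-y}\ge\bigl(\mathbb E(2+d)^y\bigr)^{-1}.\tag{6.4}$$
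Solve (6.2) for $e^{t\cdot\mathbf d}P_N^0$, sum over $\nu$, and apply (6.3) and (6.4). We obtain
$$\log\mathbb E_N^0e^{t\cdot\mathbf d}=\psi(t)\log N-\log\rho_N(t)+O(|t|\log\log N),\tag{6.5}$$
uniformly for $t$ in compact sets.

For (b), take $t$ with a single small nonzero coordinate $t_\epsilon$, of either sign. By (6.1), $\psi(t)-\kappa_\epsilon t_\epsilon<\delta|t_\epsilon|/2$. Markov's inequality and (6.5) bound the corresponding tail by $N^{-\delta|t_\epsilon|/2+o(1)}$.

For (c), take $t=y/\sqrt{\log N}$ with $y\in\mathbb R^{\mathcal E}$ fixed. The last two terms of (6.5) tend to zero. By (6.1), the joint moment generating function of the normalized variables converges to that of the stated Gaussian vector. ∎

**Proof of Theorem 3.** Apply Proposition 10 to system (II). Part (c) is the central limit theorem.

Part (b) and the Borel–Cantelli lemma give almost sure convergence along $N=2^j$. The diagrams $\nu^\pm(N)$ increase along every path of the Gelfand–Tsetlin graph. So $d^\pm(\nu(N))$ is nondecreasing, and the convergence extends to all $N$.

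Finally, the partial fraction expansion of the cotangent gives
$$\sum_{c\in\mathbb Z}\frac1{(c-z)(c-z')}=\frac{\pi\sin\pi(z-z')}{(z-z')\sin\pi z\,\sin\pi z'}.\qquad∎$$

**Proposition 11.** *If all components of $\mathbf q$ and $\tilde{\mathbf q}$ lie in $\mathcal Q^+$, then*
$$\log\mathcal A_N=-\gamma_*\log N+O(\log\log N).$$

*Proof.* Repeat the proof of Proposition 9 with $s_\epsilon=\gamma(q_\epsilon,\tilde q_\epsilon)$. Now $S(r_\epsilon)=\sqrt{S(q_\epsilon)S(\tilde q_\epsilon)}>0$, so $r_\epsilon\in\mathcal Q^+$ and $\mathbf r$ is allowed. All values $g_\epsilon(c)$ are finite, (5.1) is an equality, and $\sum_cg_\epsilon(c)=0$. By Lemma 8 and (P2),
$$C^{-1}N^{-\gamma_*}\,\mathbb E_N^{\mathbf r}(2+d)^{-C}\le\mathcal A_N\le CN^{-\gamma_*}\,\mathbb E_N^{\mathbf r}(2+d)^C.$$
Proposition 10(a) and (6.4) finish the proof. ∎

**Proof of Theorem 2.** The asymptotic formula is Proposition 11 for system (II). If the two pairs of polynomials differ, then $\gamma_*>0$ by Lemma 7.

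Let $\sigma\wedge\tilde\sigma$ be the greatest lower bound of the two spectral measures. For every $\nu$,
$$\int M_N^\omega(\nu)\,(\sigma\wedge\tilde\sigma)(d\omega)\le\min\bigl(M_N(\nu),\tilde M_N(\nu)\bigr)\le\sqrt{M_N(\nu)\tilde M_N(\nu)}.$$
Summing over $\nu$ shows that the total mass of $\sigma\wedge\tilde\sigma$ is at most $\mathcal A_N$, which tends to $0$. So the spectral measures are mutually singular. ∎

**Examples.** Take $\ell=1$, $q=(x-z)^2$ and $\tilde q=(x-\tilde z)^2$ with $z,\tilde z$ real.

If $z$ and $\tilde z$ lie between the same two consecutive integers, the quadratic in (4.2) is $(x-z)(x-\tilde z)$. Then $\gamma=\frac12(z-\tilde z)^2$.

If $z=\frac12$ and $\tilde z=\frac32$, that quadratic is $(x-1)^2+\beta$ with $\sinh(\pi\sqrt\beta)=1$. Then
$$\gamma=\frac14-\frac{\log^2(1+\sqrt2)}{\pi^2}.$$

## References

[BO1] A. Borodin, G. Olshanski, *Harmonic analysis on the infinite-dimensional unitary group and determinantal point processes*, Ann. of Math. 161 (2005), 1319–1422.

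[BO2] A. Borodin, G. Olshanski, *Random partitions and the gamma kernel*, Adv. Math. 194 (2005), 141–202.

[C] C. Cuenca, *BC type z-measures and determinantal point processes*, arXiv:1701.07060.

[FW] P. Forrester, S. O. Warnaar, *The importance of the Selberg integral*, Bull. Amer. Math. Soc. 45 (2008), 489–534.

[G] V. Gorin, *Disjointness of representations arising in harmonic analysis on the infinite-dimensional unitary group*, Funct. Anal. Appl. 44 (2010), 92–105; arXiv:0805.2660.

[Kad] K. Kadell, *The Selberg–Jack symmetric functions*, Adv. Math. 130 (1997), 33–102.

[Kak] S. Kakutani, *On equivalence of infinite product measures*, Ann. of Math. 49 (1948), 214–224.

[KOV] S. Kerov, G. Olshanski, A. Vershik, *Harmonic analysis on the infinite symmetric group*, Invent. Math. 158 (2004), 551–642.

[N1] Yu. Neretin, *Hua-type integrals over unitary groups and over projective limits of unitary groups*, Duke Math. J. 114 (2002), 239–266.

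[N2] Yu. Neretin, *Notes on Stein–Sahi representations and some problems of non-$L^2$ harmonic analysis*, arXiv:math/0411420.

[OO] A. Okounkov, G. Olshanski, *Limits of BC-type orthogonal polynomials as the number of variables goes to infinity*, arXiv:math/0606085.

[O1] G. Olshanski, *The problem of harmonic analysis on the infinite-dimensional unitary group*, J. Funct. Anal. 205 (2003), 464–524.

[O2] G. Olshanski, *Probability measures on dual objects to compact symmetric spaces and hypergeometric identities*, Funct. Anal. Appl. 37 (2003), 281–301.

[OOs] G. Olshanski, A. Osinenko, *Multivariate Jacobi polynomials and the Selberg integral*, Funct. Anal. Appl. 46 (2012), 262–278.

[Os1] A. Osinenko, *Harmonic analysis on the infinite-dimensional unitary group*, Zap. Nauchn. Sem. POMI 390 (2011), 237–285.

[Os2] A. Osinenko, *Harmonic analysis on the infinite-dimensional unitary-symplectic group*, Zap. Nauchn. Sem. POMI 403 (2012), 118–141.

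[P] D. Pickrell, *Measures on infinite dimensional Grassmann manifolds*, J. Funct. Anal. 70 (1987), 323–356.

[W] D. V. Widder, *The Laplace Transform*, Princeton University Press, 1941.

[Z] G. Zhang, *Spherical transform and Jacobi polynomials on root systems of type BC*, arXiv:math/0503735.
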